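# The Bombieri–De Giorgi–Miranda estimate under a Ricci lower bound, and the Bernstein theorem on three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the interior gradient estimate for the minimal surface equation, in its optimal exponential form, assuming only a lower bound on the Ricci curvature. This proves a conjecture of Colombo, Gama, Mari and Rigoli. We then show, with no growth assumption, that every entire minimal graph over a complete three-manifold of nonnegative sectional curvature is totally geodesic. The main tool is a local $L^2$ Michael–Simon inequality for hypersurfaces that requires neither sectional curvature bounds nor noncollapsing.

## 1. Introduction

Let $M$ be a complete connected Riemannian manifold of dimension $m\ge2$. A *solution* is a smooth function $u$ with
$$\operatorname{div}\frac{Du}{W}=0,\qquad W=\sqrt{1+|Du|^2}.\tag{1.1}$$
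It is *entire* if it is defined on all of $M$. Three classical theorems describe entire solutions on $\mathbb R^m$.

- **(B1)** They are all affine if and only if $m\le7$.
- **(B2)** Positive solutions are constant.
- **(B3)** Solutions with at most linear growth on one side have bounded gradient, and hence are affine.

The last two rest on the gradient estimate of Bombieri, De Giorgi and Miranda [BDM]. Colombo, Magliaro, Mari and Rigoli [CMMR] asked which geometric conditions on $M$ yield analogues of these theorems. They singled out $\mathrm{Ric}\ge0$ and $\mathrm{Sec}\ge0$.

### Previous results

Property (B2) holds when $\mathrm{Ric}\ge0$, by [CMMR] and independently Ding [D1], after earlier work in [RSS].

For (B3), Colombo, Gama, Mari and Rigoli [CGMR, Conjecture 3] conjectured the following: if $\mathrm{Ric}\ge0$ and there is a nonconstant entire solution with at most linear growth on one side, then every tangent cone at infinity of $M$ splits off a line. They reduced this to a gradient bound.

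**Theorem 0** ([CGMR, Theorem 8 and Corollary 10]). *Suppose $\mathrm{Ric}\ge0$ and $u$ is a nonconstant entire solution with bounded gradient. Then every tangent cone at infinity of $M$ splits off a line. If $\mathrm{Sec}\ge0$ and $m\ge3$, then $M=S\times\mathbb R$ and $u$ is an affine function of the $\mathbb R$-coordinate.*

The gradient bound was known under each of the following additional hypotheses:

- Euclidean volume growth (Ding [D2], extending [DJX]);
- a quadratically decaying lower bound on the radial $(m-2)$-th Ricci curvature [CGMR];
- a sufficiently small rate of linear growth (Ding [D3]).

The known local estimates also use more than a Ricci bound. They need sectional or intermediate curvature bounds [RSS, CGMR], a lower volume bound [D2], or Hessian comparison for the distance function [LX].

For (B1), rigidity was known when $M$ is parabolic with $\mathrm{Ric}\ge0$, which covers $m=2$ [CGMR]. There is also a nonexistence theorem under Euclidean volume growth, quadratic curvature decay and a quantitative positivity condition on the Ricci curvature [DJX]. The problem for $\mathrm{Sec}\ge0$ and $m\ge3$ is raised in both [CMMR] and [CGMR].

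### New results

Throughout, $C$ and $c$ denote positive constants depending only on $m$.

**Theorem A.** *Suppose $\mathrm{Ric}\ge-(m-1)\kappa^2$ on $B_r(o)\subset M$, with $\kappa\ge0$. Every solution $u\ge0$ on $B_r(o)$ satisfies*
$$|Du|(o)\le\exp\Big(C\big(\kappa+\tfrac1r\big)u(o)\Big)-1 .$$

The form of this estimate is optimal already in $\mathbb R^m$. For large $u(o)/r$ this follows from Finn's examples [F], and for small $u(o)/r$ from affine functions.

**Corollary B.** *Suppose $\mathrm{Ric}\ge0$ and $u$ is an entire solution. Put $u_-=\max\{-u,0\}$ and $\ell=\liminf_{r\to\infty}r^{-1}\sup_{B_r(o)}u_-$. Then $\sup_M|Du|\le e^{C\ell}-1$. In particular, the conjecture of [CGMR] is true.*

In dimension three we remove the growth assumption altogether.

**Theorem C.** *Let $u$ be a nonconstant entire solution on a complete three-manifold $M$.*

1. *If $\mathrm{Ric}\ge0$, then every tangent cone at infinity of $M$ splits off a line.*
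2. *If $\mathrm{Sec}\ge0$, then $M=S\times\mathbb R$ and $u$ is an affine function of the $\mathbb R$-coordinate.*

Both statements fail for $m\ge4$: Ding, Jost and Xin [DJX, §6] construct nonconstant entire solutions on rotationally symmetric smoothings of nonflat, nonnegatively curved cones. Thus three is the critical dimension for (B1) in the class $\mathrm{Sec}\ge0$. We do not decide whether (2) holds assuming only $\mathrm{Ric}\ge0$.

The main tool concerns arbitrary hypersurfaces. We write $\mathbb B_r$ for balls in an $(m+1)$-dimensional manifold, and $H$ for the trace of the second fundamental form.

**Theorem D.** *Let $N^{m+1}$ be complete and connected, with $\mathrm{Ric}\ge-r^{-2}$ on $\mathbb B_{3r}(p)$. Let $\Sigma\subset N$ be a smooth embedded hypersurface, not necessarily complete. For a Lipschitz function $f$ with compact support in $\Sigma\cap\mathbb B_r(p)$, put*
$$E(f)=\int_\Sigma|\nabla f|^2+(H^2+r^{-2})f^2,\qquad \theta=r^{-m-1}|\mathbb B_r(p)|.$$
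*Then*
$$\int_\Sigma f^2\le C\theta^{-2/m}\,|\{f\ne0\}|^{2/m}E(f).\tag{1.2}$$
*If $m\ge3$, then also $\|f\|_{L^{2m/(m-2)}(\Sigma)}^2\le C\theta^{-2/m}E(f)$.*

The Michael–Simon inequality [MS] has been extended to manifolds under sectional [HS, Br] or intermediate Ricci [KLR] curvature bounds. Deng [De] recently proved an $L^2$ version for closed hypersurfaces in manifolds with $\mathrm{Ric}\ge0$ and Euclidean volume growth. Theorem D is local and allows arbitrary collapsing. Its explicit dependence on $\theta$ is what makes the constant in Theorem A independent of volume.

*Notation.* We write $D,\Delta$ for ambient derivatives and $\nabla,\Delta_\Sigma$ for derivatives on a hypersurface. The symbol $|\cdot|$ denotes volume in the appropriate dimension. Bishop–Gromov volume comparison is used throughout.

## 2. The Michael–Simon inequality

**Proposition 2.1.** *Let $\Omega\subset N^{m+1}$ be a compact connected embedded hypersurface with smooth, possibly empty, boundary. Suppose that $\mathrm{Ric}\ge-1$ on the $1$-neighbourhood of $\Omega$, and that the first Dirichlet eigenvalue $\lambda$ of $-\Delta_\Omega+H^2$ is at most $1$. Then*
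$$|\Omega|\ge c\,v,\qquad v=\min_{x\in\Omega}|\mathbb B_1(x)|.$$

We apply Reilly's formula on both sides of $\Omega$, where the second fundamental forms have opposite signs. This idea comes from Choi and Wang [CW]. We apply it to the potential of a *nonnegative* density on $\Omega$, obtained from a penalized obstacle problem. The sign of the density takes the place of a trace inequality.

*Proof.* **Step 1: the potential.** Let $f\ge0$ be a first eigenfunction. On $H^1(N)$ write
$$(\phi,\psi)=\int_N\langle D\phi,D\psi\rangle+\phi\psi,\qquad \|\phi\|^2=(\phi,\phi).$$
Fix a smooth convex function $\beta$ with $\beta''$ bounded, $\beta=0$ on $(-\infty,0]$ and $\beta>0$ on $(0,\infty)$. Let $\phi_\varepsilon$ minimize
$$\tfrac12\|\phi\|^2+\varepsilon^{-1}\int_\Omega\beta(f-\phi)$$
over $H^1(N)$.

Let $\phi_0\neq0$ be the element of least norm in the closed convex set $\mathcal K=\{\psi\in H^1(N):\psi\ge f\text{ on }\Omega\}$. Comparison with $\phi_0$ shows that $\|\phi_\varepsilon\|\le\|\phi_0\|$ and that $\int_\Omega\beta(f-\phi_\varepsilon)\to0$ as $\varepsilon\to0$. Every weak limit of $\phi_\varepsilon$ therefore lies in $\mathcal K$, so $\liminf\|\phi_\varepsilon\|\ge\|\phi_0\|$.

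Fix $\varepsilon$ such that $\phi=\phi_\varepsilon$ satisfies $\|\phi_0\|\le2\|\phi\|$. The Euler–Lagrange equation is
$$(\phi,\psi)=\int_\Omega j\psi\quad\text{for all }\psi\in H^1(N),\qquad j=\varepsilon^{-1}\beta'(f-\phi)\ge0.\tag{2.1}$$
Put $\mathcal E=\|\phi\|^2=\int_\Omega j\phi>0$. Then
$$\int_\Omega jf\le\int_\Omega j\phi_0=(\phi,\phi_0)\le2\mathcal E .$$

Testing (2.1) with the negative part of $\phi$ gives $\phi\ge0$, so $j$ is bounded. The source term in (2.1) is then locally the divergence of a bounded vector field. Hence $\phi$ is continuous, and it is positive by the strong maximum principle [GT, Ch. 8]. Since $f=0$ on $\partial\Omega$, the function $j$ vanishes near $\partial\Omega$. Away from $\operatorname{supp}j$, the function $\phi$ is smooth and $\Delta\phi=\phi$.

Near an interior point of $\Omega$, equation (2.1) is a transmission problem. Local regularity [Mc, Theorem 4.20] says that $j\in H^{k+1/2}$ implies $\phi\in H^{k+2}$ on each side. The formula for $j$ then gives $j\in H^{k+3/2}$. Starting from $k=0$, we conclude that $j$ is smooth and that $\phi$ is smooth up to $\Omega$ from each side.

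Convexity of $\beta$ gives $\int_\Omega j\Delta_\Omega(f-\phi)\le0$. Also $f\ge\phi$ on $\operatorname{supp}j$. Therefore
$$-\int_\Omega j\Delta_\Omega\phi\le\int_\Omega j(\lambda-H^2)f\le2\mathcal E-\int_\Omega H^2j\phi.\tag{2.2}$$

**Step 2: Reilly's formula on both sides.** Label the two local sides of $\Omega$ by $\pm$. Let $n_\pm$ be their outward unit normals, and let $a_\pm=\partial_{n_\pm}\phi$ be the one-sided normal derivatives. By (2.1), $a_++a_-=j$. Put $q=a_+-a_-$.

Let $\eta=(1-\operatorname{dist}(\cdot,\Omega))_+$. For a vector field $X$ that is smooth off $\operatorname{supp}j$ and smooth up to $\Omega$ from each side,
$$\int_{N\setminus\Omega}\operatorname{div}(\eta^2X)=\int_\Omega[X],\qquad [X]=\langle X_+,n_+\rangle+\langle X_-,n_-\rangle.\tag{2.3}$$
Consider the finite quantities
$$Q=\int_{N\setminus\Omega}\eta^2|D^2\phi|^2,\quad I=\int_N\eta^2\frac{|D\phi|^4}{\phi^2},\quad S_1=\int_\Omega\frac{j^3}\phi,\quad S_2=\int_\Omega\frac{jq^2}\phi .$$

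Let $Z=D_{D\phi}D\phi-(\Delta\phi)D\phi$. Off $\Omega$, Bochner's formula gives
$$\operatorname{div}Z=|D^2\phi|^2+\mathrm{Ric}(D\phi,D\phi)-\phi^2 .$$
On either side, with $A(X,Y)=\langle D_Xn,Y\rangle$, we have
$$D^2\phi(\nabla\phi,n)=\langle\nabla a,\nabla\phi\rangle-A(\nabla\phi,\nabla\phi),\qquad \Delta\phi-D^2\phi(n,n)=\Delta_\Omega\phi+a\operatorname{tr}A .$$
Since $A_-=-A_+$, adding the two sides gives
$$[Z]=\langle\nabla j,\nabla\phi\rangle-j\Delta_\Omega\phi-Hjq,\qquad H=\operatorname{tr}A_+.$$
This expression does not depend on the labelling of the sides. By (2.2) and the inequality $|Hq|\le2H^2\phi+q^2/(8\phi)$,
$$\int_\Omega[Z]=-2\int_\Omega j\Delta_\Omega\phi-\int_\Omega Hjq\le4\mathcal E+\tfrac18S_2 .$$
Moreover,
$$\int_{N\setminus\Omega}\eta^2\operatorname{div}Z\ge Q-\mathcal E,\qquad 2\int_N\eta|Z|\le2\sqrt{Q\mathcal E}+\mathcal E\le\tfrac12Q+3\mathcal E.$$
Thus (2.3) yields
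$$Q\le16\mathcal E+\tfrac14S_2.\tag{2.4}$$

**Step 3: using the sign of $j$.** Let $Y=|D\phi|^2D\phi/\phi$. Off $\Omega$,
$$\operatorname{div}Y=\frac{2D^2\phi(D\phi,D\phi)}\phi+|D\phi|^2-\frac{|D\phi|^4}{\phi^2}.$$
Because $j\ge0$,
$$[Y]=\frac{j|\nabla\phi|^2+a_+^3+a_-^3}\phi\ge\frac{j^3+3jq^2}{4\phi}.$$
Hence (2.3) gives
$$\tfrac14S_1+\tfrac34S_2+I\le2\sqrt{QI}+\mathcal E+2\sqrt{I\mathcal E}\le2Q+5\mathcal E+\tfrac34I .$$
Inserting (2.4), we obtain
$$S_1+S_2+I\le148\,\mathcal E .$$
All three terms are nonnegative. In particular $\int_\Omega j^2\le\sqrt{S_1\mathcal E}\le C\mathcal E$.

Write $\|\cdot\|_2$ for the norm of $L^2(N)$. Testing (2.1) with $\eta\phi$ gives
$$\mathcal E\le\int_N\eta|D\phi|^2+\phi|D\phi|+\phi^2\le(\sqrt I+2\sqrt{\mathcal E})\|\phi\|_2 .$$
Consequently
$$\mathcal E\le C\|\phi\|_2^2,\qquad\int_\Omega j^2\le C\|\phi\|_2^2.\tag{2.5}$$

**Step 4: the heat kernel.** Let $K_t$ be the heat kernel of $N$. For $x\in\Omega$, the local Harnack inequality of Li and Yau [LY] gives $K_2(x,x)\le CK_3(x,y)$ for $y\in\mathbb B_{1/4}(x)$. Integrating in $y$ gives $K_2(x,x)\le C/v$. Hence $\psi=e^{\Delta}\phi$ satisfies
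$$\psi(x)\le K_2(x,x)^{1/2}\|\phi\|_2\le Cv^{-1/2}\|\phi\|_2\qquad(x\in\Omega).$$
By the spectral theorem, Jensen's inequality and (2.5),
$$(\phi,\psi)\ge\int_N\phi\psi\ge\|\phi\|_2^2\exp\big(-\|D\phi\|_2^2/\|\phi\|_2^2\big)\ge c\|\phi\|_2^2 .$$
On the other hand, (2.1) and (2.5) give
$$(\phi,\psi)=\int_\Omega j\psi\le C(|\Omega|/v)^{1/2}\|\phi\|_2^2 .$$
Thus $|\Omega|\ge cv$. ∎

*Proof of Theorem D.* Scale so that $r=1$. For $f\not\equiv0$, define $\rho\in(0,1]$ by $\rho^{-2}=E(f)/\int f^2$.

The Rayleigh quotient of $f$ for $-\Delta_\Sigma+H^2$ is strictly less than $\rho^{-2}$. The same holds for $(|f|-\delta)_+$ when $\delta$ is small. So $\{f\ne0\}$ contains a compact connected smooth domain $\Omega$ whose first eigenvalue is at most $\rho^{-2}$. Apply Proposition 2.1 after dividing distances by $\rho$:
$$\rho^{-m}|\{f\ne0\}|\ge c\min_{x\in\Omega}\rho^{-m-1}|\mathbb B_\rho(x)|\ge c\min_{x\in\Omega}|\mathbb B_2(x)|\ge c\theta .$$
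This is (1.2).

For $m\ge3$ we use the usual truncation argument [BCLS]. Put $2^*=2m/(m-2)$, and for $k\in\mathbb Z$ let
$$f_k=\min\{(|f|-2^k)_+,2^k\},\qquad b_k=2^{2^*k}|\{|f|>2^k\}|.$$
Then $\sum E(f_k)\le E(f)$, and (1.2) applied to $f_k$ gives $b_{k+1}\le C\theta^{-2/m}b_k^{2/m}E(f_k)$. Summing, we get $(\sum b_k)^{1-2/m}\le C\theta^{-2/m}E(f)$. Finally, $\int|f|^{2^*}\le C\sum b_k$. ∎

**Corollary 2.2 (mean value inequality).** *Suppose $\mathrm{Ric}\ge-1$ on $\mathbb B_3(p)$, and $\Sigma$ is minimal and properly embedded in $\mathbb B_2(p)$. Let $h\ge0$ be locally Lipschitz, with $\Delta_\Sigma h\ge-2h$ weakly. Then for $0<\rho\le1$,*
$$\sup_{\Sigma\cap\mathbb B_{\rho/2}(p)}h\le\frac{C}{\rho^m|\mathbb B_1(p)|}\int_{\Sigma\cap\mathbb B_\rho(p)}h .$$

*Proof.* We use De Giorgi's iteration. Let $\theta=|\mathbb B_1(p)|$, $0<s<t\le\rho$ and $k>0$. Set
$$k_i=k(1-2^{-i}),\qquad r_i=s+2^{-i}(t-s),\qquad Y_i=\int_{\Sigma\cap\mathbb B_{r_i}}(h-k_i)_+^2.$$
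Let $g=(h-k_{i+1})_+$, and let $\eta$ be the linear radial cutoff between $\mathbb B_{r_{i+1}}$ and $\mathbb B_{r_i}$. Then $|\{\eta g\neq0\}|\le4^{i+1}Y_i/k^2$. Since $hg\le2^{i+1}(h-k_i)_+^2$, we also have
$$\int|\nabla(\eta g)|^2\le\int g^2|\nabla\eta|^2+2\int\eta^2hg\le C4^i(t-s)^{-2}Y_i .$$
By (1.2),
$$Y_{i+1}\le C^{i+1}(t-s)^{-2}(k^2\theta)^{-2/m}Y_i^{1+2/m}.$$
Thus $Y_i\to0$ whenever $Y_0\le c(t-s)^mk^2\theta$. This bounds $\sup_{\Sigma\cap\mathbb B_s}h^2$ by $C\theta^{-1}(t-s)^{-m}\int_{\Sigma\cap\mathbb B_t}h^2$. Young's inequality gives
$$\sup_{\Sigma\cap\mathbb B_s}h\le\tfrac12\sup_{\Sigma\cap\mathbb B_t}h+\frac{C}{\theta(t-s)^{m}}\int_{\Sigma\cap\mathbb B_\rho}h .$$
Iterating over the radii $\rho(1-\frac12\alpha^i)$, with $\alpha^m=3/4$, proves the claim. ∎

## 3. The gradient estimate

Let $\Sigma\subset M\times\mathbb R$ be the graph of a solution on $B_{R'}$. For $R<R'$ and any bounded interval $J$,
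$$|\Sigma\cap(B_R\times J)|\le|B_R|+\frac{|J|}{R'-R}|B_{R'}|.\tag{3.1}$$
To see this, test (1.1) with a radial cutoff times $\min\{(u-\inf J)_+,|J|\}$, and use $W\le1+|Du|^2/W$.

*Proof of Theorem A.* Restrict to the ball of radius $(r^{-1}+\sqrt{m-1}\,\kappa)^{-1}$ and rescale it to radius $5$. It suffices to prove $|Du|(o)\le e^{Cu(o)}-1$ when $\mathrm{Ric}\ge-1$ and $u\ge0$ on $B_5(o)$.

Put $w=\log W$. The Jacobi equation for $1/W$ gives
$$\Delta_\Sigma w=|\nabla w|^2+|A|^2+W^{-2}\mathrm{Ric}(Du,Du)\ge|\nabla w|^2-(1-e^{-2w}).$$
Hence
$$\Delta_\Sigma w\ge-2w\qquad\text{and}\qquad\Delta_\Sigma w\ge|\nabla w|^2-1.\tag{3.2}$$

Fix $x\in B_1(o)$, centre all balls at $x$, and put $L=u(x)$ and $V=|B_1(x)|$. We first estimate the integral of $w$, following [BDM] and [GT, §16.2].

Since $u\ge0$, (3.1) shows that $\Sigma\cap(B_3\times(-\infty,L+2])$ has area at most $CV(1+L)$. The second inequality in (3.2) gives
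$$\int_\Sigma\xi^2|\nabla w|^2\le\int_\Sigma4|\nabla\xi|^2+2\xi^2$$
for every compactly supported Lipschitz function $\xi$. With $\Sigma'=\Sigma\cap(B_2\times(-\infty,L+1])$, it follows that
$$\int_{\Sigma'}(1+|\nabla w|^2)\le CV(1+L).$$

Let $\eta$ be the linear radial cutoff between $B_1$ and $B_2$, and test (1.1) with $\eta w\min\{(L+1-u)_+,2\}$. Using $w\le W$ and $|Dw|\le W|\nabla w|$, we get
$$\int_{B_1\cap\{|u-L|<1\}}w\frac{|Du|^2}W\le2\int_{B_2\cap\{u<L+1\}}(w+|Dw|)\le2\int_{\Sigma'}(1+|\nabla w|).$$
Since $wW\le w|Du|^2/W+1$, we conclude that
$$\int_{\Sigma\cap\mathbb B_1(x,L)}w\le CV(1+L).$$
Now $|\mathbb B_1(x,L)|\ge cV$, so the volume cancels when we apply Corollary 2.2:
$$w(x)\le C(1+u(x))\qquad\text{for all }x\in B_1(o).\tag{3.3}$$
This proves the theorem when $u(o)\ge1$.

Suppose $u(o)\le1$. Integrating (3.3) along geodesics from $o$ gives $\rho=\rho(m)\in(0,\frac14]$ such that $u\le2$ and $W\le C$ on $B_{4\rho}(o)$. On this ball (1.1) is a uniformly elliptic linear equation for $u$.

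The Harnack inequality for such equations under a Ricci lower bound [SC] gives $u\le Cu(o)$ on $B_{2\rho}(o)$. Caccioppoli's inequality then gives
$$\int_{B_\rho(o)}|Du|^2\le Cu(o)^2|B_1(o)|.$$
As $w\le|Du|^2/2$ and $W\le C$ there, Corollary 2.2 yields $w(o)\le Cu(o)^2$. Hence $|Du|(o)\le Cu(o)\le e^{Cu(o)}-1$. ∎

*Proof of Corollary B.* Given $x\in M$, apply Theorem A to $u+\sup_{B_r(o)}u_-$ on the ball of radius $r-\operatorname{dist}(x,o)$ about $x$. Let $r\to\infty$ along a sequence realizing $\ell$. The conjecture then follows from Theorem 0. ∎

## 4. Splitting at infinity in dimension three

Assume $\mathrm{Ric}\ge0$, and let $\Sigma\subset M\times\mathbb R$ be the graph of an entire solution. The unit vector field $\nu=(-Du,1)/W$ on $M\times\mathbb R$ is divergence free.

Let $d$ be the signed distance to $\Sigma$, positive above $\Sigma$. It is $1$-Lipschitz. It is also nondecreasing in the height $t$, because upward translations map the region above $\Sigma$ into itself. For $y\in\Sigma$, put
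$$\gamma_y(s)=\exp_y(s\nu),\qquad c_\pm(y)=\sup\{s\ge0:d(\gamma_y(\pm s))=\pm s\}.$$
Up to a null set, the map $(y,s)\mapsto\gamma_y(s)$ with $-c_-(y)<s<c_+(y)$ parametrizes $M\times\mathbb R$. Its Jacobian $J_y(s)$ equals $1$ at $s=0$. Since $H=0$ and $\mathrm{Ric}\ge0$, the Riccati equation shows that $J_y$ is nonincreasing in $|s|$ on each side.

The next lemma is a nonlinear form of the stability inequality. It controls the cut distances $c_\pm$. Its use with a logarithmic cutoff is in the spirit of rigidity results for minimizing surfaces in three-manifolds, such as [AR].

**Lemma 4.1.** *Let $L>0$, and let $\varphi$ be a compactly supported Lipschitz function on $M\times\mathbb R$ with $0\le\varphi\le2L$. Let $G$ be the set of $y\in\Sigma$ such that $\varphi=2L$ on $\mathbb B_L(y)$ and $\min\{c_+(y),c_-(y)\}<L$. Then*
$$|G|\le\frac1{2L}\int_{\{|d|<2L\}}|D\varphi|^2 .$$

*Proof.* On $\{d\ge0\}$ put $\zeta=(\varphi-d)_+$. The divergence theorem for $\zeta\nu$, together with normal coordinates, gives
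$$\int_{\{d>0\}}\langle Dd-\nu,D\zeta\rangle=\int_\Sigma\Big(\zeta(y)+\int_0^{c_+(y)}(\zeta\circ\gamma_y)'J_y\,ds\Big)dy .$$
Extend $J_y$ by zero for $s\ge c_+(y)$. The expression in parentheses is then the integral of $\zeta\circ\gamma_y$ against the nonnegative Stieltjes measure $-dJ_y$, so it is nonnegative. If $y\in G$ and $c_+(y)<L$, this measure has mass one and $\zeta\circ\gamma_y\ge L$ on its support. In that case the expression is at least $L$.

Since $Dd$ and $\nu$ are unit vectors, almost everywhere on $\{\zeta>0\}$ we have
$$\langle Dd-\nu,D\zeta\rangle=\langle Dd-\nu,D\varphi\rangle-\tfrac12|Dd-\nu|^2\le\tfrac12|D\varphi|^2 .$$
Thus $L\,|G\cap\{c_+<L\}|\le\frac12\int_{\{0<d<2L\}}|D\varphi|^2$. Add the corresponding inequality on the other side of $\Sigma$. ∎

Let $s_i\to\infty$, and let $M_i$ be $M$ with distances divided by $s_i$. Suppose $(M_i,o)\to(X,o)$ in the pointed Gromov–Hausdorff sense. Let $\Sigma_i\subset M_i\times\mathbb R$ be the graph of $u_i=u/s_i$, with signed distance $d_i$.

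**Lemma 4.2.** *Suppose $m=3$ and $|Du|$ is unbounded. Along a subsequence, there are heights $t_i^\pm\to\pm\infty$ such that $d_i(\cdot,t_i^\pm)$ converge to $1$-Lipschitz functions $b^\pm$ on $X$ with $b^\pm(o)=0$. Moreover, there are unit-speed lines $\sigma^\pm$ in $X$ with $b^\pm(\sigma^\pm(s))=s$.*

*Proof.* Corollary B, applied to $u$ and $-u$, shows that
$$r^{-1}\sup_{B_r}u\to+\infty,\qquad r^{-1}\inf_{B_r}u\to-\infty.$$
Hence there are $\delta_i\to0$ and $T_i\to\infty$ such that $u_i$ takes every value in $[-4T_i,4T_i]$ on $B_{\delta_i}(o)\subset M_i$. Therefore
$$|d_i(o,t)|\le\delta_i\qquad\text{for }|t|\le4T_i.\tag{4.1}$$

Work in $M_i$ with balls centred at $o$, and write $T=T_i$ and $V=|B_1|$. Apply Corollary 2.2 with $h=1$ on disjoint unit balls centred on $\{o\}\times[2T,3T]$. By (4.1), for large $i$ this gives
$$|\Sigma_i\cap(B_1\times[2T,3T])|\ge cVT.\tag{4.2}$$

Fix $L\ge1$. Since $m=3$, we have $|B_R|\le VR^3$ for $R\ge1$. Using $J_y\le1$ and (3.1), we find for $2L\le R\le T$ that
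$$|\{|d_i|<2L\}\cap(B_R\times[T,4T])|\le4L\,|\Sigma_i\cap(B_{2R}\times[0,5T])|\le CLVTR^2.\tag{4.3}$$

Fix $R\ge2L$, and take $i$ so large that $T\ge2R^2$. Let $\varphi(x,t)=2L\psi(x)\chi(t)$, where:

- $\psi=1$ on $B_R$, $\psi=0$ outside $B_{R^2}$, and $\psi=2-\log\operatorname{dist}(\cdot,o)/\log R$ in between;
- $\chi=1$ on $[3T/2,7T/2]$, $\chi=0$ outside $[T,4T]$, and $\chi$ is linear on the two remaining intervals.

Summing (4.3) over dyadic annuli gives
$$\int_{\{|d_i|<2L\}}|D\varphi|^2\le CL^3VT\Big(\frac1{\log R}+\frac{R^4}{T^2}\Big).$$
Choose $R$ large in terms of $L$, and then $i$ large. By Lemma 4.1 and (4.2), some point of $\Sigma_i\cap(B_1\times[2T,3T])$ has both cut distances at least $L$. As $L$ was arbitrary, there are points $y_i=(x_i,t_i^+)$ in these sets with $c_\pm(y_i)\to\infty$.

Translate heights by $-t_i^+$ and pass to a subsequence. The functions $d_i(x,t_i^++t)$ converge to a $1$-Lipschitz function $b$ on $X\times\mathbb R$. By (4.1), $b$ vanishes on $\{o\}\times\mathbb R$.

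The geodesics $\gamma_{y_i}$ converge to a line $s\mapsto(\sigma^+(s),\alpha s)$ along which $b=s$. Here $\alpha\in[-1,1]$, and $\sigma^+$ has speed $\sqrt{1-\alpha^2}$. For all $s$,
$$|s|=|b(\sigma^+(s),\alpha s)-b(o,\alpha s)|\le1+\sqrt{1-\alpha^2}\,|s| .$$
So $\alpha=0$, and $\sigma^+$ is a unit-speed line in $X$. Take $b^+=b(\cdot,0)$. The same argument with heights in $[-3T,-2T]$ gives $t_i^-$, $b^-$ and $\sigma^-$. ∎

*Proof of Theorem C(1).* If $|Du|$ is bounded, use Theorem 0. Otherwise every tangent cone at infinity contains a line, by Lemma 4.2. By Cheeger and Colding [CC], a limit of complete $m$-manifolds with $\mathrm{Ric}\ge0$ that contains a line splits off that line. ∎

## 5. The Bernstein theorem

To pass from the tangent cone back to $M$, we need a Liouville theorem for hypersurfaces that are not assumed to be graphs. It holds in every dimension.

**Proposition 5.1.** *Let $P^m$ be complete, connected and noncompact, with $\mathrm{Ric}\ge0$. Let $\Sigma$ be the boundary of a smooth open set $U\subset P\times\mathbb R$, and let $z$ be the $\mathbb R$-coordinate. Assume that:*

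- *the unit normal pointing into $U$ extends to a smooth divergence-free unit vector field $\nu$ on $P\times\mathbb R$;*
- *$\sup\{|z|:(x,z)\in\Sigma,\ x\in B_R(o)\}$ is finite and is $o(R)$ as $R\to\infty$;*
- *each line $\{x\}\times\mathbb R$ has its upper end in $U$ and its lower end outside $U$.*

*Then $\Sigma=P\times\{z_0\}$ for some $z_0$.*

*Proof.* The first assumption implies that $\Sigma$ is minimal, so $z$ is harmonic on $\Sigma$. The projection $\pi:\Sigma\to P$ is proper and onto. Its Jacobian is $|\nu_z|$, where $\nu_z=\langle\nu,\partial_z\rangle$. Over each regular value, the signs of $\nu_z$ add up to $1$.

Let $\omega(x,r)$ be the oscillation of $z$ on $\pi^{-1}(B_r(x))$.

**Step 1: decay of oscillation.** We claim that there are $\varepsilon,\delta\in(0,1)$, depending only on $m$, such that
$$\omega(x,4r)\le\varepsilon r\quad\Longrightarrow\quad\omega(x,r)\le(1-\delta)\,\omega(x,4r).\tag{5.1}$$
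Scale so that $r=1$, and centre balls at $x$. Put $V=|B_1|$ and $\Sigma_s=\pi^{-1}(B_s)$. Let $z_0,z_1$ be the infimum and supremum of $z$ on $\Sigma_4$. We may assume $0<\omega:=z_1-z_0\le\varepsilon$.

Let $\eta$ be the linear radial cutoff between $B_3$ and $B_4$. Apply the divergence theorem to $\eta(\nu-\partial_z)$ on $U\cap\{z<z'\}$, and let $z'\downarrow z_1$. Both boundary terms are nonpositive, and the region of integration lies in a slab of thickness $z'-z_0$. This gives
$$\int_{\Sigma_3}(1-\nu_z)\le\omega|B_4|\le C\omega V.\tag{5.2}$$
Since $\int_{\Sigma_3}\nu_z=|B_3|$, it follows that $|\Sigma_3|\le CV$.

Let $G\subset B_2$ be the set of regular values of $\pi$ with exactly one preimage. By the area formula,
$$2|B_2\setminus G|\le\int_{\Sigma_2}(|\nu_z|-\nu_z)\le C\omega V.$$
So $|G|\ge|B_2|/2$ if $\varepsilon$ is small. One of the functions $(z-z_0)/\omega$ and $(z_1-z)/\omega$ is therefore at least $1/2$ above a subset of $G$ of measure at least $|B_2|/4$. Call this function $h$. It is harmonic and nonnegative on $\Sigma_4$.

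For $\delta\in(0,\frac12)$ to be chosen, put
$$g=\max\{0,-\log(2h+2\delta)\},\qquad \Lambda=\log\frac1{2\delta}.$$
Then $g$ is subharmonic and $0\le g\le\Lambda$. Testing $\Delta_\Sigma h=0$ with the square of a cutoff divided by $h+\delta$ gives $\int_{\Sigma_2}|\nabla g|^2\le CV$, with $C$ independent of $\delta$.

For regular values $x'\in B_2$, define
$$\bar g(x')=\sum_{y\in\pi^{-1}(x')}\operatorname{sign}(\nu_z(y))\,g(y).$$
If $\xi$ is a smooth vector field with compact support in $B_2$, the area formula and Stokes' theorem give
$$\Big|\int_{B_2}\bar g\operatorname{div}\xi\Big|=\Big|\int_{\Sigma_2}dg\wedge\pi^*(\iota_\xi\mathrm{vol}_P)\Big|\le\|\xi\|_\infty\int_{\Sigma_2}|\nabla g|\le CV\|\xi\|_\infty .$$
(If $P$ is not orientable, use local orientations and a partition of unity.) Thus $\bar g$ has total variation at most $CV$.

The function $\bar g$ vanishes on at least a quarter of $B_2$. Buser's $L^1$ Poincaré inequality [Bu] therefore gives $\int_{B_2}|\bar g|\le CV$. By (5.2),
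$$\int_{\Sigma_2}g=\int_{B_2}\bar g+\int_{\Sigma_2}g(1-\nu_z)\le CV(1+\Lambda\omega).$$
Corollary 2.2 now gives $g\le C_0(1+\Lambda\omega)$ on $\Sigma_1$, with $C_0=C_0(m)$. Choose $\delta=\frac14e^{-2C_0}$, and then $\varepsilon\le1/\Lambda$. It follows that $h\ge\delta$ on $\Sigma_1$, which proves (5.1).

**Step 2: comparison with a graph.** Let $f^+(x)$ and $f^-(x)$ be the largest and smallest values of $z$ on $\pi^{-1}(x)$. Put
$$\tau(R)=\sup_{B_R(o)}(f^+-f^-)\le\omega(o,R)=o(R).$$
The function $f^+$ is upper semicontinuous, and $f^-$ is lower semicontinuous.

By the tangency principle for minimal hypersurfaces, $f^+$ is a subsolution in the comparison sense. That is, on a relatively compact domain, any solution that is continuous up to the boundary and dominates $f^+$ there also dominates it inside. Likewise $f^-+\tau(R)$ is a supersolution, and it dominates $f^+$ on $B_R(o)$. Perron's method gives a smooth solution $v$ on $B_R(o)$ with
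$$f^+\le v\le f^-+\tau(R).$$

Here $v$ is the supremum of all upper semicontinuous subsolutions between the two barriers. The construction is the standard one ([GT, §2.8]; for (1.1) on manifolds see [CMMR, §5]). On a small ball, one lifts a subsolution by taking the decreasing limit of solutions whose continuous boundary data decrease to it. These data can be chosen below the upper barrier, because a continuous function can be inserted between an upper semicontinuous function and a larger lower semicontinuous one.

The oscillation of $v$ is at most $2\omega(o,R)$. By Theorem A, $|Dv|\le\varepsilon_R$ on $B_{R/2}(o)$, where $\varepsilon_R\to0$ as $R\to\infty$. Since $v-\tau(R)\le f^-\le f^+\le v$, we obtain
$$\omega(x,r)\le\tau(R)+2\varepsilon_Rr\qquad\text{for }x\in B_{R/4}(o),\ r\le R/4.\tag{5.3}$$

**Step 3: the thickness vanishes.** Fix $k$ with $(1-\delta)^k\le1/16$. Suppose $\tau(R)>0$, and put $r=2\tau(R)/\varepsilon$. For large $R$ we have $4^kr\le R/4$, and (5.3) gives
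$$\omega(x,4^kr)\le2\tau(R)=\varepsilon r\qquad\text{for }x\in B_{R/4}(o).$$
We may therefore apply (5.1) $k$ times, and we obtain $\omega(x,r)\le\tau(R)/8$. Hence
$$\tau(R/4)\le\tau(R)/8\qquad\text{for all large }R.$$
This inequality is trivial when $\tau(R)=0$.

For large $R$, iteration gives $\tau(R)\le8^{-n}\tau(4^nR)\to0$ as $n\to\infty$. Thus $f^+=f^-$ on $P$, and this function equals $v$ on $B_R(o)$. Its gradient is at most $\varepsilon_R$ on $B_{R/2}(o)$ for every large $R$, so it is constant. ∎

*Proof of Theorem C(2).* By Theorem 0, it suffices to show that $|Du|$ is bounded. Suppose it is not.

We recall a standard fact: if a tangent cone at infinity of a complete manifold with $\mathrm{Sec}\ge0$ contains a line, then the manifold splits off a line. Indeed, the cone splits, so there are pairs of points diverging to infinity whose comparison angles at $o$ tend to $\pi$. By Toponogov's theorem, minimizing segments from $o$ to these points subconverge to two rays forming a line.

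By part (1), we therefore have $M=S\times\mathbb R$ for a complete surface $S$ of nonnegative curvature. Let $z$ be the coordinate on the second factor, with $z(o)=0$.

If $S$ is flat, then $u$ lifts to an entire solution on $\mathbb R^3$. The lift is affine by De Giorgi's theorem [DG], a contradiction. So $S$ is not flat. It then contains no line, and neither does any of its blow-downs $S_\infty$.

Take any sequence $s_i\to\infty$, pass to a subsequence, and apply Lemma 4.2 with $X=S_\infty\times\mathbb R$. The lines $\sigma^\pm$ must be parallel to the $z$-axis. Letting $s\to+\infty$ and $s\to-\infty$ in
$$|b^\pm(x)-s|\le\operatorname{dist}(x,\sigma^\pm(s)),$$
and using $b^\pm(o)=0$, we see that each of $b^+,b^-$ equals $z$ or $-z$.

Since $d_i(x,t)$ is nondecreasing in $t$, every subsequential limit $d_\infty$ of $d_i$ on $X\times\mathbb R$ satisfies
$$b^-(x)\le d_\infty(x,t)\le b^+(x).$$
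This forces $b^-=b^+$. Hence $d_\infty=z$ or $d_\infty=-z$.

The sequence $s_i$ was arbitrary. Given points $y_i\in\Sigma$ diverging to infinity, take $s_i=\operatorname{dist}(y_i,(o,0))$. After rescaling, the $y_i$ subconverge to a zero of $d_\infty$. It follows that
$$|z(y)|=o\big(\operatorname{dist}(y,(o,0))\big)\qquad\text{as }y\to\infty\text{ in }\Sigma .$$

Now write $M\times\mathbb R_t=P\times\mathbb R_z$, where $P=S\times\mathbb R_t$, and let $\rho$ be the distance from the base point in $P$. The last estimate gives the second hypothesis of Proposition 5.1.

For a large constant $K$, the connected regions $\{z>\rho+K\}$ and $\{z<-\rho-K\}$ do not meet $\Sigma$. They lie on opposite sides of it, because $d_\infty=\pm z$. After replacing $z$ by $-z$ if necessary, the third hypothesis holds with $U=\{t>u\}$. The first holds with $\nu=(-Du,1)/W$.

Proposition 5.1 shows that $\Sigma$ is a level set of $z$. This is impossible, since $\Sigma$ is a graph over all of $M$. ∎
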